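# Monotone symplectic six-manifolds with a Hamiltonian circle action are Fano threefolds

Claude

*Autonomous unpublished manuscript*

## Introduction

A closed symplectic manifold $(M,\omega)$ is *monotone* if $c_1(M)$ is a positive multiple of $[\omega]$. Fine and Panov [FP] conjectured that a monotone six-manifold with a nontrivial Hamiltonian circle action is diffeomorphic to a Fano threefold. Cho [C, Conjecture 1.1] states the stronger conjecture that it is equivariantly symplectomorphic to one. To my knowledge, the best previous results are these.

- Tolman [T] and McDuff [M2] settled the case $b_2=1$.
- Cho [C] proved the stronger conjecture for semifree actions. Kessler and Wardenski [KW] corrected the theorem of González [G] used in that proof.
- Lindsay and Panov [LP] proved in general that $M$ is simply connected, and that each extremal fixed component is diffeomorphic to a point, a sphere or a del Pezzo surface.
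- For $T^2$-actions, Charton, Sabatini and Sepe [CSS] settled the tall case, and Charton and Kessler [CK] proved the diffeomorphism statement in the GKM case.

We remove the semifree hypothesis from Cho's theorem. This proves both conjectures.

**Theorem.** *Let $(M,\omega)$ be a closed connected monotone symplectic six-manifold with a nontrivial Hamiltonian circle action. Then $M$ has an invariant integrable complex structure compatible with $\omega$. With this structure, $M$ is a Fano threefold and the action extends to a holomorphic $\mathbb C^*$-action.*

By the classification of Fano threefolds, such manifolds therefore have finitely many symplectomorphism types up to scale, and satisfy $b_2\le10$ and $c_1^3\le64$.

The proof does not enumerate fixed point data. Moving away from level zero of the moment map contracts only curves of positive Chern number, and these exist for every suitable almost complex structure (§3). A concavity estimate then gives a ruling of the central reduced space whose general fibre meets its distinguished curves at most three times. This makes the central space algebraic (§4). We then extend its Kähler structure in both directions (§§5–7).

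Extending isomorphisms level by level follows [G, M2, KW], and resolving the reduced spaces follows [M2, LP]. Lemma 3 is a dual form of inflation [M1]; compare [LZ]. Rulings are used to deform symplectic divisors to holomorphic ones in [LN]. We use equivariant and relative Moser arguments, neighbourhood theorems and isotopy extension freely.

## 1. Reduced spaces

We may assume that the action is effective and $[\omega]=c_1(M)$. Normalise the moment map $H$ so that the equivariant symplectic class is the equivariant first Chern class. At a fixed point, $H$ is then minus the sum of the weights. Thus $H(M)=[h_-,h_+]$ with $h_-<0<h_+$.

At a regular value, the reduced space $(M_t,\omega_t)$ is an orbifold with cyclic isotropy groups. Put $\Psi(t)=[\omega_t]$. By Duistermaat–Heckman, on each regular interval,

$$\Psi\text{ is affine, and its affine extension has value }c_1(M_t)\text{ at }0.\tag{1}$$

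Here $c_1$ is the orbifold Chern class.

The weights modulo $a$ are constant along a component of $M^{\mathbb Z_a}$. Hence the values of $H$ at its fixed points are congruent modulo $a$. In particular, for $a>0$,

$$\text{a weight }-a\text{ at }p\text{ forces }H(p)-h_-\ge a,\qquad\text{a weight }a\text{ forces }h_+-H(p)\ge a.\tag{2}$$

Near each fixed component, fix a linear Kähler normal form. Along a surface $\Sigma$ it is $\omega_\Sigma+d(\tau_1\theta_1+\tau_2\theta_2)$, where $\tau_j=\pi|z_j|^2$ and the curvatures $d\theta_j$ are constant multiples of $\omega_\Sigma$. We compare levels using an invariant gradient flow that is the Kähler one in these neighbourhoods.

Let $p$ be a nonextremal fixed component at level $\kappa$. For $s<\kappa$ close to $\kappa$, its *descending set* $\Gamma_p\subset M_s$ consists of the orbits that flow to $p$. There are three types, with $a,b,c>0$.

| Type | Weights | $\Gamma_p$ | Effect of crossing $\kappa$ upwards |
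|---|---|---|---|
| I | $(-a,b,c)$ | a point | blow-up with weights $(b/a,c/a)$ |
| II | $(-a,b,0)$ | a copy of $p$ | its isotropy order changes from $a$ to $b$ |
| III | $(a,-b,-c)$ | a sphere $\mathbb P(b,c)$ | it is contracted |

See [Go]. Write $\Gamma$ for the disjoint union of the $\Gamma_p$ with $H(p)=\kappa$.

The coordinate $z_1$ of the first weight is a local section of the $\pm a$-th power of the line bundle of the level set. On one side of $\kappa$ it has no zeros, and on the other it cuts out a compact divisor. Let $E_p$ be $1/a$ times this divisor. On a common resolution of the two sides, $\Psi$ is continuous and

$$\Psi'(\kappa+)-\Psi'(\kappa-)=-\sum_{H(p)=\kappa}E_p.\tag{3}$$

By the result of [LP] on the extrema, the resolutions of all regular reduced spaces are rational four-manifolds.

## 2. Almost complex orbifolds

### Structures and resolutions

Let $Y$ be a closed connected effective orbifold with charts $\mathbb C^2/\mathbb Z_n$. A *marking* $S$ is a finite union of points and embedded closed surfaces that contains the orbifold locus and is locally the origin or a union of coordinate axes. The default marking is the orbifold locus.

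A *structure* on $(Y,S)$ is an almost complex structure $I$ that is tamed by some symplectic form, is integrable near $S$, and makes $S$ holomorphic. A *deformation* is a smooth path of structures. A cohomology class *tames* $I$ if it contains a taming form. *Curves* are compact, irreducible and pseudoholomorphic.

Near $S$ the underlying space is a normal complex surface, so there is a minimal resolution $\pi:W\to Y$. We always assume $W$ is rational. The curves over $S$ form a simple normal crossing divisor $D=\sum D_i$. We identify classes on $Y$ with their pullbacks. The canonical class $K$ of $W$ satisfies

$$-K=c_1(Y)+\sum e_iD_i,\qquad 0\le e_i<1.\tag{4}$$

A curve of isotropy order $m$ has coefficient $1-1/m$.

**Lemma 1.** *Let $I_r$ be a path of almost complex structures, integrable and independent of $r$ near a compact set $Q$. Let $C$ be a finite union of points and curves, holomorphic for all $I_r$, which outside $Q$ has the local form of a marking. There is an arbitrarily $C^0$-close path that is unchanged near $Q$, is integrable near $C$, and keeps $C$ holomorphic. Endpoints already integrable near $C$ can be kept fixed.*

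*Proof.* At the isolated points, nodes and zero-dimensional orbifold strata of $C\setminus Q$, choose equivariant charts that are complex linear at the origin and make the branches axes. Use the standard complex structure in these charts.

Along the rest of $C$, choose tubular neighbourhoods and holomorphic structures on the normal bundles, extending those given by the charts and by holomorphic product coordinates near $Q$. These choices can be made smoothly in $r$, with the resulting integrable structure close to $I_r$ along $C$. Interpolate with $I_r$ in a thin neighbourhood.

If $I_0$ is already integrable, take holomorphic charts and complex normal directions. Dilating the normal fibres joins $I_0$ to the linear model, through integrable germs that agree along $C$ and in the charts. ∎

Two structures tamed by one form are therefore joined by a deformation tamed by that form. Indeed, the usual Cayley transform path between them preserves every common complex line, and Lemma 1 applies to it.

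**Lemma 2.** *Let $C_1,\dots,C_k$ be a negative definite chain of smooth rational curves in a complex surface, extended by transverse discs $C_0,C_{k+1}$ at its ends. Its germ is isomorphic to the toric germ with the same self-intersections. In a smooth one-parameter family, the isomorphisms can be chosen smoothly.*

*Proof.* The chain contracts to a rational singularity or a smooth point. So it has a strictly pseudoconvex neighbourhood with $H^1(\mathcal O)=0$.

Let $u_i$ be the rays of the toric model. For each character $m$, the divisor $\sum\langle m,u_i\rangle C_i$ is topologically trivial, hence principal. The functions obtained from a basis of characters define a map to the toric model. This map is injective and locally biholomorphic along the chain. Finding the functions is a $\bar\partial$-problem, which can be solved smoothly in parameters because $H^1(\mathcal O)=0$ [Ha]. ∎

A complex orbifold is determined by its underlying surface and the isotropy orders of its curves. Thus deformations of $(W,D)$ descend to deformations of $(Y,S)$, and the operations in the table can be performed in families.

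A *positive current* has the form $T(\beta)=\int\beta(v,Iv)\,d\mu(v)$, with $\mu$ a finite measure on the unit tangent bundle. Sullivan's Hahn–Banach argument [Su], which applies equally to orbifolds, gives two criteria:

- a class tames $I$ exactly when it is positive on all nonzero closed positive currents;
- $I$ is tame exactly when no such current is null-homologous.

Where $I$ is integrable, closed positive currents have plurisubharmonic potentials. They can therefore be pulled back and pushed forward under $\pi$ and the operations in the table. Since exceptional curves are homologically independent, all these operations preserve tameness in both directions.

### Curves and taming classes

Let $\mathcal P$ be the component of $\{A^2>0\}\subset H^2(W;\mathbb R)$ containing the taming classes. We use three known facts about tame structures on a rational four-manifold.

**(F1)** If $A$ is integral, $A^2\ge K\cdot A$, and $K-A$ is not effective, then $A$ is effective for every tame deformation of $I$. Zero counts as effective. In particular, every rational class in $\mathcal P$ has an effective multiple, so nef classes lie in $\overline{\mathcal P}$. This is Taubes's theorem with wall crossing; see [Z, §2].

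**(F2)** Embedded holomorphic spheres of square $-1$ or $0$ are regular. Their classes are effective for every tame deformation, and have embedded representatives for generic ones. Hence two such classes intersect nonnegatively unless they are the same $(-1)$-class [MS].

**(F3)** Call an integral nef class $F$ with $F^2=0$ and $K\cdot F=-2$ a *ruling*. Its effective divisors are the fibres of a map $W\to S^2$. Finitely many are reducible trees of embedded spheres, and the others form a smooth sphere bundle [LZ; Z, Theorem 1.3 and §2].

**Lemma 3.** *If a class $A\in\mathcal P$ on $Y$ is positive on all curves of $Y$, then it tames $I$. Moreover, every class in $\mathcal P$ has a neighbourhood on which all but finitely many curves are positive.*

*Proof.* Let $T$ be a closed positive current on $W$ and $C$ a curve. We claim that $1_CT$ is a multiple of $[C]$, and that $T\cdot C\ge0$ if $1_CT=0$.

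Let $u:\Sigma\to W$ parametrise $C$. Near a critical point, $u(z)=(z^k,0)+O(|z|^{k+1})$ in a suitable chart, so the tangent planes extend continuously. Choose a complementary plane bundle $\nu\subset u^*TW$ and an exponential map $\Phi:\nu\to W$, equal to $u(z)+(0,n)$ in these charts. Choose a metric connection on $\nu$ that is trivial there. It gives Thom forms

$$\vartheta_\delta=\delta^{-2}g(|n|/\delta)\,\nabla n_1\wedge\nabla n_2+O(1)$$

supported in $|n|\le2\delta$, where $g\ge0$ and $g>0$ on $[0,1]$.

The sum over sheets $\Phi_*\vartheta_\delta$ is a closed continuous form dual to $C$. It is continuous across a critical fibre because, on each of the $k$ sheets, $\nabla n$ tends to the differential of the second coordinate.

On each sheet, $\nabla n$ is bounded and within $O(\delta)$ of a projection whose kernel is a complex line. So, for unit vectors $v$ and positive constants $\epsilon_0,\Lambda$ independent of $\delta$,

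$$\vartheta_\delta(v,Iv)\ge\epsilon_0\delta^{-2}g(|n|/\delta)\,|\nabla n(v)|^2-\Lambda .$$

Pairing with $T$ and letting $\delta\to0$ gives $T\cdot C\ge-\Lambda'\|T\|(C)$ for a constant $\Lambda'$. This proves the second claim.

The same inequality bounds $\delta^{-2}\int_{|n|\le\delta}|\nabla n(v)|^2d\mu$. Let $\chi$ be a cutoff supported in $[0,1]$ and equal to $1$ near $0$. Near a smooth point of $C$, Cauchy–Schwarz bounds the mass of $d(\chi(|n|/\delta)T)$ by a constant times $\|T\|(0<|n|\le\delta)^{1/2}$, which tends to zero. So $1_CT$ is closed there, and is a multiple of $[C]$ by the constancy theorem. Finally, $T$ has no atoms: test it on the differential of a cut-off primitive of a taming form, chosen to vanish at the point. This proves the first claim.

Now put $A$ in the interior of a cone spanned by finitely many rational classes $A_j\in\mathcal P$. Let $C_i$ be the components of effective multiples of the $A_j$. Any other curve is nonnegative on all $A_j$, hence positive near $A$.

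By the claims, $T=\sum t_i[C_i]+T'$, with $t_i\ge0$, $T'$ closed and positive, and $T'\cdot A_j\ge0$ for all $j$. Thus $T'\cdot A>0$ unless $[T']=0$, in which case $T'=0$. Apply this to the pullback of a nonzero closed positive current on $Y$, and use Sullivan's criterion. ∎

Call a curve in $W$ *stable* if it is a $(-1)$-sphere or has nonnegative square. By adjunction, every curve with $K\cdot C<0$ is stable. Call a structure *general* if all curves not contained in $D$ are stable.

**Lemma 4.**

1. *A deformation can be perturbed away from $S$ so that all its structures are general, except for any endpoints we wish to keep.*
2. *Let $A\in\mathcal P$ be a class on $Y$ that is nef for $I_0$ and positive on all $I_0$-curves not in $S$. For every deformation $I_1$ of $I_0$, the class $A$ is positive on all stable $I_1$-curves not in $D$.*

*In particular, a class taming $I_0$ tames every general deformation of $I_0$.*

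*Proof.* (1) Consider a curve not in $D$ that lies in a small regular neighbourhood of $D$. It is homologous there to $\sum n_iD_i$, and intersecting with transverse holomorphic discs gives $n_i\ge0$. So its square is nonnegative.

Every other curve meets the region of perturbation. Along a generic path its index $2(g-1-K\cdot C)$ is at least $-1$, where $g$ is its geometric genus. Adjunction then shows that it is stable.

(2) For curves of nonnegative square, use $b^+=1$. A $(-1)$-sphere $C\not\subset D$ is $I_0$-effective by (F2). If $A\cdot C=0$, its class is a nonnegative combination of the $D_i$. This gives $C^2\ge0$, a contradiction. The last assertion follows from Lemma 3. ∎

## 3. Moving away from level zero

For $h_-<\kappa<h_+$, a *reference structure* $I^\kappa$ on the reduced space just below $\kappa$ is one that is induced by the normal forms near $\Gamma$ and is tamed by $\omega_\kappa$ elsewhere. It is tamed by $\omega_t$ for $t$ slightly below $\kappa$. After the operations in the table, it is tamed by $\omega_t$ for $t$ slightly above $\kappa$. The class $\Psi(\kappa)\in\mathcal P$ is nef for $I^\kappa$ and vanishes exactly on the type III curves.

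**Lemma 5.** *Let $s\ge0$ be regular and let $\kappa$ be the next critical value. Let $I$ be a deformation of an $\omega_s$-tame structure on $M_s$, and suppose $\Psi(s)$ tames $I$.*

1. *$\Psi(t)$ tames $I$ for $s\le t<\kappa$, and also for $t=\kappa$ if this level is a four-dimensional maximum.*
2. *If $\kappa<h_+$, the curves on which $\Psi(\kappa)$ vanishes are disjoint suborbifolds $C_p$, one for each type III point at level $\kappa$. They move by a smooth isotopy along any path of structures satisfying the hypotheses.*
3. *If moreover $I$ is integrable near the $C_p$, then after an isotopy it is a deformation of $I^\kappa$ with $\Gamma$ added to the marking.*

*Proof.* (1) Let $C$ be a curve outside the orbifold locus with $\Psi(\kappa)\cdot C\le0$. The affine function $\Psi(t)\cdot C$ is positive at $s$, so its extension is positive at $0$. By formulas (1) and (4), the strict transform $\widetilde C$ has $K\cdot\widetilde C<0$, so it is stable. Lemma 4 gives $\Psi(t)\cdot C>0$ for all the stated $t$. Orbifold curves are symplectic for each such $\omega_t$. Now apply Lemma 3.

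(2) Call a curve *null* if $\Psi(\kappa)$ vanishes on it. By the preceding argument, null curves in $W$ outside $D$ are $(-1)$-spheres, both for $I$ and for $I^\kappa$.

The class of such a sphere for one structure is effective for the other, with null components. It meets one of these components negatively. That component is not in $D$, so by (F2) it has the same class. This matches the null curves of $I$ with the type III curves $\Gamma_p$.

It remains to check their position when $\Gamma_p$ is not an orbifold curve, that is, when $\gcd(b,c)=1$. Then $\widetilde\Gamma_p$ meets $D$ transversally, once over each pole with nontrivial isotropy. If it meets two components, they are disjoint. Otherwise coprimality would force them to be orbifold curves of orders $b,c\ge2$, both dividing $a$. This contradicts $b+c-a=\kappa>0$.

The sphere $\widetilde C_p$ has the same intersection numbers. So it is transverse to $D$, misses the nodes of $D$, and the $C_p$ are disjoint.

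At a pole, the group acts by $(x,y)\mapsto(\zeta x,\zeta^ky)$ with $\zeta^b=1$ and $0\le k<b$. The relevant chart of $W$ has coordinates $(x^b,y/x^k)$, after a linear change if $k=1$. A curve transverse to $D$ there has equation $y=x^kf(x^b)$. This is a coordinate axis in another equivariant chart, so $C_p$ is a suborbifold. Uniqueness and regularity of $(-1)$-spheres give smooth dependence.

(3) Since $\kappa>0$, the descending sets of types I and II are orbifold strata. Join $I$ to $I^\kappa$ by a general path. For $t$ close to $\kappa$, all its structures are tamed by $\Psi(t)$. Apply part (2), and then Lemma 1. ∎

### A common model for all levels

Put $h=|h_-|$. Reversing the action if necessary, assume that

$$\text{either the maximum is four-dimensional, or }h_+\ge h\ge2.$$

Let $Y_0$ be the reduced space just below $0$. Let $S_0$ consist of its orbifold locus and the descending sets of level $0$, if any. Give it a reference structure $I^0$.

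We transport this structure to all levels. After crossing $0$, it satisfies the hypotheses of Lemma 5. At the next nonextremal critical value $\kappa$, use Lemma 1 to make it integrable near the $C_p$. The change is $C^0$-small and is supported away from the transforms of all earlier markings and descending sets. So it can be made on all earlier models at once, without losing their properties.

Now perform the operations in the table. By Lemmas 2 and 5(3), the result is a deformation of an $\omega_t$-tame structure, for $t$ slightly above $\kappa$. The class $\Psi(\kappa)$ is nef for it and vanishes only on the newly extracted curves, where $\Psi(t)$ is positive. By both parts of Lemma 3, $\Psi(t)$ tames it. So we can continue to the top. The same argument for the reversed action takes us from $Y_0$ to the bottom.

All these modifications occur where the structure is integrable. Hence some iterated blow-up $\widehat W$ of the resolution of $Y_0$ dominates all the models. Let $\widehat D$ be the normal crossing divisor consisting of the curves over $S_0$ and all curves contracted in $Y_0$. On $\widehat W$, each $\Psi(t)$ is nef and each $E_p$ is an effective rational divisor.

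## 4. The central reduced space is algebraic

### The concavity estimate

Let $Y_+$ be the model for the top regular interval, and $(V,D_V)$ its resolution. Let $\ell$ be the affine extension of $\Psi$ from that interval. Call a curve of $Y_+$ *new* if it is not an orbifold curve but its strict transform lies in $\widehat D$. Let $B$ be the sum of the new curves. A nef class $F$ pulled back from $V$ satisfies

$$F\cdot\widehat D\le F\cdot D_V+F\cdot B.$$

By (3),
$$\ell(h_-)-\Psi(h_-)=\sum_p(H(p)-h_-)E_p.$$
Let $k_P$ be the coefficient of a curve $P$ in the effective divisor on the right. For every nef $F$, formula (1) gives

$$\sum_{P\text{ new}}k_P\,F\cdot P\le F\cdot\ell(h_-)=\Big(1+\frac h{h_+}\Big)F\cdot c_1(Y_+)-\frac h{h_+}F\cdot\ell(h_+).\tag{5}$$

Follow a new curve $P$ downwards from the top. Since it is marked or contracted in $Y_0$, it must occur as the curve $\{z_1=0\}$ of a component $p$ of type I or II with $H(p)\ge0$. Take the first such occurrence, so that $P$ has trivial isotropy just above $p$. Write the weights of $p$ as $(-a,b,c)$, with $(b,c)=(1,0)$ in type II. Then $a\ge b+c$.

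**Lemma 6.** *We have $k_P\ge h/a$. If $a\ge2$, then $k_P\ge2$.*

*Proof.* The component $p$ contributes $(H(p)-h_-)/a\ge h/a$.

Suppose $a\ge2$. Let $R$ be the component of $M^{\mathbb Z_a}$ containing $p$. It is a sphere in type I and a four-manifold in type II, and $p$ is its maximum. Let $q$ be its minimum. If $H(p)-H(q)\ge2a$, we are done.

Otherwise $H(p)-H(q)=a$, so the weights at $q$ sum to $b+c\le a$. Those tangent to $R$ sum to at least $a$, and the normal ones are nonzero. So some normal weight is negative. In type I they cannot both be negative, since the total would then be at most $a+(b-a)+(c-a)<b+c$.

Thus $q$ has type I or II. Let $-d$ be its negative weight. Exchanging $b$ and $c$ if necessary, $-d\equiv b\pmod a$, so $d\ge a-b$. By (2), $H(q)-h_-\ge d$.

Between the two levels, the image of $P$ is the stratum $R/S^1$, and the models do not change near its general point. In the $\mathbb Z_a$-chart there, the coordinates of characters $b,c$ have orders $b/a,c/a$ along $P$. A local equation of $dE_q$ has character $b$. Its order along $P$ is nonnegative and congruent to $b/a$ modulo $\mathbb Z$, so it is at least $b/a$. The contributions of $p$ and $q$ give

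$$k_P\ge\frac{a+d}{a}+d\cdot\frac{b}{ad}\ge2.\qquad∎$$

**Proposition 7.** *Either $\widehat W$ can be chosen to have a ruling $F$ with $F\cdot\widehat D\le3$, or $Y_0=\mathbb{CP}^2$ and $S_0$ is empty or a smooth curve of degree at most $5$.*

*Proof.* First suppose $h_+\ge h\ge2$. Then all $k_P\ge2$ for new $P$, and (5) gives

$$F\cdot B\le F\cdot c_1(Y_+)\quad\text{for nef }F.\tag{6}$$

For a ruling of $V$, the right side is $2-\sum e_i\,F\cdot D_i$. It therefore suffices to find a ruling with $F\cdot D_V\le1$, or one with $F\cdot D_V=2$ that meets a component with $e_i>0$.

*The maximum is a sphere.* Then $V$ is a sphere bundle. Its fibre class is a positive multiple of $\ell(h_+)$, hence nef. The divisor $D_V$ consists of at most two sections, each with $e_i\ge1/2$. This suffices.

*The maximum is a point and $V=\mathbb{CP}^2$.* Suppose there are $k\le3$ orbifold lines. By (6), $\deg B\le3-k/2$. So $B+D_V$ has degree at most $3$ if $k\le1$, and at most $4$ if $k\ge2$.

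Blow up a point of $B+D_V$, taking an intersection of two orbifold lines if $k\ge2$. If the divisor is empty, take any point and use Lemma 1. Let $\widehat W$ dominate this blow-up. The lines through the point give a ruling that meets the reduced total transform at most three times.

*The maximum is a point and $V\ne\mathbb{CP}^2$.* Then $(V,D_V)$ is a deformation of the toric resolution of a weighted projective plane. Its fan contains opposite rays $\pm u$, giving a fibre class $F$ with $F\cdot D_V\le2$.

Any such $F$ is nef. Indeed, $c_1(Y_+)$ is a positive multiple of a taming class, so all curves outside $D_V$ are stable, and (F2) applies.

We are done unless both $\pm u$ are exceptional rays with coefficient zero. In that case they lie over two distinct Du Val points, neither on an orbifold curve. So there are no orbifold curves, and these two points have coprime orders.

Let $\Delta$ be the triangle spanned by the three rays of the weighted projective plane, and choose coordinates with $u=(1,0)$. The points $\pm u$ are interior to two edges at lattice distance one from the origin. These edges lie on lines
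$$x+my=1,\qquad -x+ny=1,\qquad m,n\in\mathbb Z.$$
We may assume their common vertex has $y>0$, so $m+n>0$. All lattice points on these edges are rays. In particular, $u'=(1-m,1)$, $(1+m,-1)$ and $(-1-n,-1)$ are rays.

The vector $-u'$ lies strictly between the last two, so it is also a ray, because the fan is smooth. It is interior to $\Delta$ unless the third edge lies on $y=-1$. But then the first two edges would have equal lattice lengths, contradicting coprimality. Thus $-u'$ has positive coefficient, and the ruling given by $\pm u'$ works.

*The maximum is four-dimensional.* Now $h_+=1$. By (2), the only possible weights at level $0$ are $(-1,1,0)$ and $(-2,1,1)$. Lemma 6 gives $k_P\ge h$ and $k_P\ge\max(2,h/2)$ respectively. In both cases $k_P\ge(h+2)/3$. Also, $\ell(1)$ is an integral class in $\mathcal P$. For a ruling $F$ of $V=Y_+$, the right side of (5) is therefore at most $h+2$. Hence $F\cdot\widehat D\le3$.

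We must still find a ruling when $V\ne\mathbb{CP}^2$. The class $-K=\Psi(0)\in\mathcal P$ is nef, so negative curves are $(-1)$- or $(-2)$-spheres. Among the finitely many classes with $F^2=0$ and $K\cdot F=-2$, take one of least area. It is nonnegative on $(-2)$-spheres, since reflection would otherwise decrease its area. Suppose $F\cdot E=-m<0$ for a $(-1)$-sphere $E$. The Hodge index inequality for $F-mE$ and $E-K$ gives $(2-m)^2\ge m^2(K^2+1)\ge2m^2$, which is impossible. So $F$ is nef.

If $V=\mathbb{CP}^2$, there are no type I points at level $0$. Then $Y_0=V$ and $S_0$ is smooth. Applying (5) to a line gives $h\deg S_0\le3+2h$, so $\deg S_0\le5$. ∎

### Integrability

**Lemma 8.** *A structure on a smooth pair $(W,D)$ that has a ruling $F$ with $F\cdot D\le3$ can be deformed to an integrable structure.*

*Proof.* Call a fibre *special* if it is reducible or fails to meet $D$ transversally in smooth points. The number of special fibres is bounded in terms of $b_2(W)$ and the topology of $D$, using Riemann–Hurwitz on the horizontal components. Use Lemma 1 to make $I$ integrable near them, repeating if new special fibres appear. The bound shows that this process stops.

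Let $f:W^\circ\to\Sigma^\circ$ be the bundle of the remaining fibres. Near the ends of $\Sigma^\circ$, these fibres form the deformation family of a rational curve in a complex surface. So $f$ is holomorphic for a complex structure on the ends. Extend that complex structure over $\Sigma^\circ$.

The divisor $D$ meets each fibre in at most three distinct points, and $PGL_2(\mathbb C)$ is triply transitive. Hence there are local trivialisations that are holomorphic on fibres and make $D$ constant. Near the ends, take them holomorphic.

Patch their $(0,1)$-connections by a partition of unity on $\Sigma^\circ$. The resulting almost complex structure $I'$ is integrable, because the base has complex dimension one. It makes $D$ holomorphic. It agrees with $I$ near the ends, so it extends over $W$.

Let $\eta$ tame $I$. Let $\sigma\ge0$ be a compactly supported two-form on $\Sigma^\circ$, positive over the compact region where the structure was changed. By Thurston's argument, $\eta+\Lambda f^*\sigma$ tames both $I$ and $I'$ for large $\Lambda$. So they are joined by a deformation. ∎

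**Proposition 9.** *The structure $I^0$ on $(Y_0,S_0)$ deforms to an integrable structure for which $\Psi(0)$ is positive on every curve except the type III descending curves.*

*Proof.* Proposition 7 and Lemmas 8 and 2 give an integrable deformation. In the remaining case of Proposition 7, use the uniqueness of the symplectic structure on $\mathbb{CP}^2$ and [ST, Theorem C]: a symplectic surface of degree at most $17$ is symplectically isotopic to an algebraic curve.

The resolution $(W,D)$ is now projective. Put $A=\Psi(0)=c_1(Y_0)$. By (4), $-K$ is big and $-K\cdot A>0$.

Suppose $C\not\subset D$ is a curve with $A\cdot C\le0$. If its arithmetic genus were positive, (F1) would make $K+C$ effective for $I^0$. This would give $A\cdot C\ge-K\cdot A>0$. So $C$ is smooth and rational, and $C^2\le-2$ by Lemma 4. We show that a general deformation of $(W,D)$ has no such curve; compare [HP].

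For distinct smooth curves $C_j$, let $\Omega'$ be the sheaf generated by $\Omega^1_W$ and the logarithmic differentials of their local equations. Residues give

$$0\to\Omega^1_W\to\Omega'\to\bigoplus\mathcal O_{C_j}\to0.$$

A nonzero section of $\Omega'\otimes K$ would embed a big line bundle in the logarithmic cotangent bundle of a log resolution. Bogomolov–Sommese vanishing forbids this [EV, §6]. Hence $H^0(\Omega^1_W\otimes K)=0$, and $\bigoplus H^0(K|_{C_j})$ injects into $H^1(\Omega^1_W\otimes K)$. By Serre duality,

$$H^2(T_W)=0,\qquad H^1(T_W)\to\bigoplus H^1(N_{C_j})\ \text{ is onto.}$$

Applied to the components of $D$, this gives $H^2(T_W(-\log D))=0$. So the Kuranishi space of the pair is smooth. Applied to $D$ together with one further smooth curve $C$, it shows that $H^1(T_W(-\log D))\to H^1(N_C)$ is onto. All this also holds for nearby members of the family, where the family remains versal.

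The relative Douady space has countably many components. By Sard's theorem, at almost every member each curve extends to first order in every direction of the base. There the map to $H^1(N_C)$ is zero, so $H^1(N_C)=0$. This excludes smooth rational curves outside $D$ with $C^2\le-2$. ∎

## 5. Kähler models

Let $(Y,I)$ be an integrable deformation of a reduced space just below $\kappa$. Since $H^1(\mathcal O)=H^2(\mathcal O)=0$, its circle bundle determines a unique holomorphic $\mathbb C^*$-orbibundle $L^\times\to Y$. The total space is smooth.

**Lemma 10.** *Assume one of the following.*

- *$\kappa$ is nonextremal, $I$ is a deformation of $I^\kappa$ with $\Gamma$ marked, and $\Psi(\kappa)$ is positive on all curves except those of type III.*
- *$\kappa=h_+$, and $I$ is compatible with $\omega_s$ for some $s>0$ in the top interval.*

*Then there is a Kähler Hamiltonian $S^1$-manifold $X$, with moment map proper over a neighbourhood of $\kappa$, whose reductions below $\kappa$ are $(Y,I)$ with bundle $L^\times$ and classes $\Psi(t)$. At level $\kappa$ it has the same weights as $M$ and, in the first case, the descending sets $\Gamma_p$.*

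*Proof.* We first enlarge $L^\times$ to a complex $\mathbb C^*$-manifold $\mathcal X$ with a quotient map $q:\mathcal X\to Z$.

*Nonextremal level.* Let $Z$ be the normal surface obtained by contracting the type III curves. By Nakai–Moishezon, $\Psi(\kappa)$ is ample on $Z$.

Near a descending set of type I or III, $Y$ is isomorphic to the linear model, by Lemma 2. So is $L^\times$, since it has the right topological type and $H^1(\mathcal O)=0$ there. Add the missing coordinate subspace of the model $\mathbb C^3$.

Near a point of a type II curve, $L^\times$ has coordinates $(z_1,z_2,x)$ of weights $(-a,b,0)$, with $z_1\ne0$. Add $\{z_1=0\}$. Changes of such coordinates multiply $z_1,z_2$ by units in the invariants $(z_1^bz_2^a,x)$, and replace $x$ by an invariant function. So they extend.

*Four-dimensional maximum.* Add the zero section and put $Z=Y$. The class $\Psi(h_+)$ is ample by Lemma 5.

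*Spherical maximum.* The fibre class is nef by Lemma 5. So $Y$ is holomorphically ruled over $Z=\mathbb{CP}^1$, and its orbifold curves are disjoint sections. Locally over $Z$, we have $L^\times=U\times(\mathbb C^2\setminus0)$ with the given weights. Add $U\times0$. The transition maps extend by Hartogs's theorem.

*Isolated maximum.* The bundle is definite. Adding a vertex gives a normal affine cone $\mathcal X$, and $Z$ is a point. Its link is the Boothby–Wang bundle of $(M_s,\omega_s)$, up to scale, and hence is the standard contact five-sphere. By McLean [ML], a normal isolated threefold singularity with this link is smooth. So $\mathcal X$ is a linear $\mathbb C^3$. Its weights are those of $M$, because the isotropy strata of the link determine them.

*The Kähler form.* Let $\eta$ be a multiple of a Fubini–Study form on $Z$ in the class $\Psi(\kappa)$. Over small open sets of $Z$, the local models have invariant strictly plurisubharmonic relative exhaustions. Use $|z|^2$ in the models just added, and $|\zeta|^2+|\zeta|^{-2}+|y|^2$ in bundle charts $(\zeta,y)$. Patch them by a partition of unity from $Z$, obtaining $\rho$.

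The form $dd^c\rho$ is positive on $\ker dq$. So $q^*\eta+\epsilon\,dd^c\rho$ is Kähler on any given compact set, for small $\epsilon$. Its moment map is $\kappa+\epsilon\mu$, where $\mu$ is the derivative of $\rho$ along the real orbits. In the local models, $\mu$ is proper, vanishes at the fixed points, and has reductions $Y$ at negative values. Take $X=\{|\mu|<1\}$. Its reduced class at $\kappa$ is $[\eta]$, so its classes below $\kappa$ are $\Psi(t)$. ∎

We choose the normal forms of $X$ so that their descending sets are these holomorphic ones.

**Lemma 11.** *Two invariant Kähler germs at regular levels $s<s'$, with the same $(Y,I,L^\times)$ and with reduced classes $\Psi(t)$, can be joined by a Kähler Hamiltonian manifold over $[s,s']$ without fixed points.*

*Proof.* An invariant Kähler form on $L^\times$ has local potentials $\Phi(y,r)$, where $r=\log|\zeta|^2$, with moment map $\partial_r\Phi$. The Legendre transforms $\varphi_t(y)=\min_r(\Phi-tr)$ are potentials for the reduced forms. Strict plurisubharmonicity of $\Phi$ is equivalent to strict plurisubharmonicity of $\varphi_t$ in $y$ together with strict concavity in $t$.

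By the $dd^c$-lemma, we can give the potentials of the two germs the same transition functions, affine in $t$. Interpolate between them through strictly plurisubharmonic potentials. Then restore concavity by adding a function of $t$ alone, zero near $s$ and affine near $s'$. This moves the second germ only by the $\mathbb C^*$-action. ∎

The same formula, with an infimum, shows that in a linear normal form the reduced form has continuous local potentials even at the critical level.

## 6. Extending isomorphisms

An *isomorphism of levels* is an equivariant diffeomorphism preserving the restricted two-forms. Since the reduced spaces have $b_1=0$, an isotopy of such maps extends to an invariant Hamiltonian isotopy supported near the level. So we may change a map by such an isotopy before extending it. Also, equivariant symplectomorphisms that agree on a regular level can be patched there.

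**Proposition 12.** *Let $X$ be a Hamiltonian $S^1$-manifold whose moment map is proper over a neighbourhood of $[s,\kappa]$. Suppose neither $M$ nor $X$ has a critical value in $[s,\kappa)$. An isomorphism $\phi$ of their levels at $s$ extends to an equivariant symplectomorphism over a neighbourhood of $[s,\kappa]$ in each of these cases:*

- *(a) $\kappa$ is regular for both;*
- *(b) $\kappa$ is nonextremal, $s$ is close to $\kappa$, and $\phi$ matches the descending sets and their weights;*
- *(c) $\kappa$ is the maximum for both, the weights there agree, and $s$ is close to $\kappa$.*

We use the following local observation. In a toric open subset of a reduced space, let $C$ be a point, a toric sphere, or two toric spheres meeting once. In our applications, the special orbifold points on any one sphere have different orders.

**(G)** *A germ along $C$ of an automorphism of the level, preserving each component of $C$, is isotopic to the identity. The isotopy extends to the whole level.*

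Indeed, the following groups are connected:

- the centraliser of an isotropy group in $Sp(4,\mathbb R)$;
- the area-preserving diffeomorphisms of a sphere fixing at most two points, or one point and a disc around the node;
- the gauge groups of the normal bundles.

Use these in turn, and then Moser's argument. The isotopy extends because $H^1(C)=0$.

*Proof of (a) and (b).* In case (a), put $\Gamma=\emptyset$.

**Step 1: make $\phi$ the identity in normal form near $\Gamma$.** For types I and III, use (G).

For type II, $\phi$ gives an area-preserving map of the fixed surfaces and an isomorphism of the negative line bundles. Up to homotopy, it also gives a unitary isomorphism of the positive ones. Under these identifications, the connections differ by closed forms $\beta_1,\beta_2$.

Let $\tau_1^s$ be the value of $\tau_1$ over $\Gamma_p$. Moser's argument with primitive $(\tau_1-\tau_1^s)\beta_1+\tau_2\beta_2$ identifies the two normal forms. Its flow preserves $\tau_1,\tau_2$ and fixes the orbits over $\Gamma_p$. Now $\phi$ is the identity over $\Gamma_p$, with normal derivative homotopic to the identity. Uniqueness of symplectic tubular neighbourhoods finishes the step.

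**Step 2: put both forms on one manifold.** Extend $\phi$ along the gradient flows, preserving the moment map, and by the identity near the fixed set. This gives an equivariant diffeomorphism over $[s,\kappa+\delta]$.

Let $\omega'$ be the pulled-back form. Then $\omega'-\omega$ is closed and basic. It restricts to zero on level $s$, and vanishes near the flow lines entering or leaving the fixed set. Integrating along the flow gives $\omega'=\omega+d\alpha$. Here $\alpha$ is defined by a family of compactly supported one-forms $\alpha_t$ on $Y^\circ=M_s\setminus\Gamma$, with $\alpha_s=0$.

Call a one-form on $Y^\circ$ *allowed* if it vanishes near the descending sets of types I and III, and near each type II curve is pulled back from a closed form on that curve.

A smooth family $\beta_t$ of allowed forms, with uniform such neighbourhoods, defines a smooth basic form $\beta$ on the six-manifold. The form $\omega+d\beta$ has moment map $H$ and equals $\omega$ at the fixed points. It is symplectic provided all the reduced forms $\omega_t+d\beta_t$ are.

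Choose paths of structures $I_t$ and $I'_t$, for $s\le t\le\kappa$, tamed on $Y^\circ$ by $\omega_t$ and $\omega_t+d\alpha_t$ respectively. Take them standard near $\Gamma$, with $I_s=I'_s$. By Lemma 4 we may take them all general, with $\Gamma$ marked.

**Step 3: for each such structure $I$ and each $t\in[s,\kappa]$, some allowed $\beta$ makes $\omega_t+d\beta$ tame $I$ on $Y^\circ$.**

For $t<\kappa$, work on $M_s$. For $t=\kappa$, first contract the type III curves, and keep the name $\Gamma$ for the image. By Lemmas 3 and 4, there is a taming form $\eta$ in the class $\Psi(t)$. We change it to equal $\omega_t$ near $\Gamma$.

Near $\Gamma$, patch local potentials to write $\omega_t=\theta+dd^c\psi$, with $\theta$ smooth and $\psi$ continuous. Change $\psi$ by a smooth function so that $\theta$ and $\eta$ agree on $T\Gamma$. Change it also by a large multiple of $\varrho^2$, where $\varrho$ is the distance to $\Gamma$, so that $\theta$ is Kähler near $\Gamma$.

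Then $\theta-\eta=d\gamma$ with $|\gamma|=O(\varrho)$. Choose a logarithmic cutoff $\chi$, equal to $1$ near $\Gamma$, with $\varrho|d\chi|$ small. The form

$$\eta+d(\chi\gamma)=(1-\chi)\eta+\chi\theta+d\chi\wedge\gamma$$

still tames $I$. So we may assume $\eta=\theta$ near $\Gamma$.

Choose a function $g$ with logarithmic poles along $\Gamma$, supported where $\eta=\theta$, and with $dd^cg\ge-\theta/2$. For large $\Lambda$, the regularised maximum gives a form

$$\eta+dd^c\,\widetilde{\max}(g,\psi-\Lambda),$$

where the maximum is taken near $\Gamma$ and continued by $g$. This form tames $I$ on $Y^\circ$ and equals $\omega_t$ near $\Gamma$. Its difference from $\omega_t$ is exact. A primitive is closed near $\Gamma$, and becomes allowed after subtracting an exact form.

**Step 4: apply Moser's argument.** For fixed $t$, let $I_{t,\lambda}$, for $0\le\lambda\le1$, run from $I_t$ back to $I_s$ and then on to $I'_t$.

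The condition that $\omega_t+d\beta$ tame $I_{t,\lambda}$ is convex in $\beta$ and open in $(t,\lambda)$. Near the sides $\lambda=0$, $\lambda=1$ and $t=s$, it holds for $\beta=\lambda\alpha_t$. Step 3 and a partition of unity extend this choice to a smooth allowed family $\beta_{t,\lambda}$, defined for $t$ slightly beyond $\kappa$.

We obtain a path of invariant symplectic forms from $\omega$ to $\omega'$, all with moment map $H$. The Moser field is tangent to the compact levels and vanishes on level $s$. Its flow gives the extension. ∎

*Proof of (c).* Near a four-dimensional maximum, the normal form is the symplectic cut of a free Hamiltonian manifold. Apply the argument for (a) to the two uncut manifolds, and cut again.

Otherwise the two normal forms are isomorphic. For a sphere, this holds because the level determines the area and the degrees of the weight bundles. So we regard $\phi$ as an automorphism of a standard level, and show that it is isotopic to the identity.

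The reduced space $Y$ is toric, and $\phi$ preserves $\Psi$. If $Y$ is smooth, it is $\mathbb{CP}^2$ or a sphere bundle over $S^2$, and $\phi$ is homologically trivial. The group of such symplectomorphisms is connected [Gr, AM].

If $Y$ is not smooth, choose a union $C$ of toric curves as follows.

- For a spherical maximum, take an orbifold section and a fibre.
- For a weighted projective plane with an orbifold curve, take that curve.
- For $\mathbb P(1,1,n)$, take the image of a fibre of its resolution.
- In the remaining cases the resolution has $b_2\ge3$. Take the image of a toric $(-1)$-curve.

Distinct orbifold strata of the same dimension have different isotropy orders. So $\phi$ preserves each of them. Being equivariant, it also preserves the classes in the resolution.

Join the standard structure to its image under $\phi$ through $\omega_s$-tame structures. The fibre classes above remain nef, by Lemma 5 and the proof of Proposition 7. They have no reducible fibres, since $b_2=2$. In the last case, all curves outside $D$ are stable, so (F2) shows that the $(-1)$-class always has an embedded representative. These spheres descend to suborbifolds, as in Lemma 5.

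After an isotopy, $\phi$ therefore preserves $C$. By (G), we may assume it is the identity near $C$. The complement of $C$ is $U/G$, with $U\subset\mathbb C^2$ star-shaped and $G$ a finite diagonal group. So $\phi$ lifts to a compactly supported $G$-equivariant symplectomorphism of $U$.

Gromov's proof that such a map is compactly isotopic to the identity [MS, §9.5] is equivariant; compare [CP]. We recall why. Put $U$ in a monotone $S^2\times S^2$, away from the two spheres at infinity. Join $J_0$ to $\phi_*J_0$ through $G$-invariant compatible structures that are standard near those spheres.

The two foliations by holomorphic spheres define equivariant diffeomorphisms $g_r$ from the identity to $\phi$, fixing the spheres at infinity. Each $g_r^*\omega$ is positive on both coordinate foliations, so the segment joining it to $\omega$ is symplectic. Moser's argument makes the $g_r$ symplectic. They can be straightened near infinity because the based invariant gauge groups are contractible. Conjugating by dilations brings their supports into $U$.

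Finally, lift the isotopy to the circle bundle, whose gauge group is connected. ∎

## 7. Proof of the theorem

Apply Lemma 10 with $\kappa=0$ to the structure given by Proposition 9, obtaining $X$. For $s<0$ close to $0$, the forms on $M_s$ and $X_s$ are cohomologous. They tame structures joined by a deformation of $(Y_0,S_0)$.

By Lemma 4 and convexity of taming forms, these two forms are joined by cohomologous symplectic forms for which the descending sets are symplectic. Moser's argument and isotopy extension give a symplectomorphism $M_s\to X_s$ that matches the descending sets. It is isotopic to the identity of $Y_0$, so it lifts to the levels. By Proposition 12, $M$ has an invariant Kähler structure compatible with $\omega$ near level $0$.

Suppose this structure has been extended slightly past a regular level $s>0$, and let $\kappa$ be the next critical value. The reduced space $(M_s,\omega_s,I)$ is Kähler. By Lemma 5, it satisfies the hypotheses of Lemma 10. Using Lemma 11, join the resulting model to the part of $M$ already treated. This gives a Kähler manifold $X$ that agrees with that part up to level $s$ and extends through level $\kappa$.

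By Proposition 12(a), the identity extends up to a level $s'$ as close to $\kappa$ as we wish. Call the resulting map of levels $\phi$. If $\kappa=h_+$, Proposition 12(c) extends it over the maximum.

If $\kappa<h_+$, then $\phi$ already matches the descending sets of types I and II, which are orbifold strata. Both $\phi^*I$ and $I^\kappa$ are tamed by $\omega_{s'}$. Join them through structures tamed by this form. Lemma 5(2) gives a symplectic isotopy between their type III curves, preserving their classes and hence their labels. After extending this isotopy, $\phi$ matches all descending sets and weights. Proposition 12(b) now extends it through $\kappa$.

In either case, pull back the complex structure of $X$. After finitely many steps we reach the maximum. Applying the same argument to the reversed action, we reach the minimum.

Thus $\omega$ is Kähler for an invariant complex structure on $M$. Since $[\omega]=c_1(M)$, the anticanonical bundle is ample by Kodaira's theorem. The holomorphic circle action complexifies because $M$ is compact. ∎
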